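\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\pth}{\partial_\theta}
\newcommand{\lap}{\lessapprox}

\begin{document}
\title{Stability and kinetic blocking of radial, monotone\\ clouds of point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ identical point vortices in $\R^2$, with the exact Biot--Savart interaction, drawn independently from a smooth, radially decreasing profile with a Gaussian-type tail. We prove that the profile persists up to times $N^{5/8-\varepsilon}$, and that its fluctuations keep the size $N^{-1/2}$. For suitable profiles near the Gaussian, the lifetime exceeds the collisional time $N$. This is a rigorous form of the kinetic blocking predicted for monotone vortices. The proof constructs an almost invariant measure by correcting the entropy twice, first with Arnold's quadratic form and then with inviscid damping.
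\end{abstract}

\section{Introduction}

Since Onsager \cite{On}, a planar vortex has often been pictured as a cloud of many point vortices. This paper asks how long such a cloud keeps a \emph{radial, monotone} shape.

The point vortex system is
\begin{equation}\label{pv}
\dot x_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad i=1,\dots,N .
\end{equation}
The energy and the angular impulse $\sum|x_i|^2$ are conserved, so distinct points never collide. The flow $X\mapsto X(t)=(x_1(t),\dots,x_N(t))$ is global and preserves Lebesgue measure. The vorticity of the cloud is $\mu_t=\frac1N\sum_i\delta_{x_i(t)}$.

Put $I=|x|^2/2$. We call a radial probability density $\zeta=e^{-V}$ \emph{admissible} if
\begin{equation}\label{adm}
\partial_IV=h\Big(\frac1{1+I}\Big)\quad\text{for some positive }h\in C^\infty([0,1]).
\end{equation}
Examples are all smooth densities that have $\partial_I\zeta<0$ and are Gaussian outside a disk. The initial configuration has the law $\PP=\zeta^{\otimes N}$, and $\E$ is the expectation.

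\subsection{Main results}

For the Euler equations, the stability of the circular patch is due to Wan--Pulvirenti \cite{WP} and Sideris--Vega \cite{SV}. Monotone profiles were treated by Marchioro--Pulvirenti \cite{MP85} in a disk, and by Choi--Lim \cite{CL} in $\R^2$ for nonnegative perturbations. These results hold for all time because the flow preserves the measure of each level set of the vorticity. For \eqref{pv} this constraint carries no information.

The mean-field limit \cite{Sch,JW,Se} does connect \eqref{pv} with the Euler equations. Its constants grow exponentially in time, so it reaches only $t\lesssim\log N$. For smooth interaction kernels, Caglioti--Rousset \cite{CR} showed that stable equilibria survive for a small power of $N$.

Our first theorem concerns the singular kernel. It also passes the time $N^{1/2}$, at which velocity fluctuations of size $N^{-1/2}$ could add up to a displacement of order one.

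\begin{thm}\label{thm1}
Let $\zeta$ be admissible and let $\varepsilon>0$. There are $C,\beta>0$ such that for all $N\ge2$ and $T\ge1$,
\begin{equation}\label{main1}
\PP\Big(\sup_{|t|\le T}\|\mu_t-\zeta\|_{H^{-4}(\R^2)}>\frac{2\log N}{\sqrt N}\Big)\le C\big(TN^{-5/8+\varepsilon}\big)^\beta .
\end{equation}
\end{thm}

The next theorem controls the whole $N$-particle law. Events that are unlikely at time zero remain unlikely.

\begin{thm}\label{thm2}
In the same setting, every Borel set $\mathcal A\subset\R^{2N}$ satisfies
\begin{equation}\label{main2}
\PP\big(X(t)\in\mathcal A\big)\le C\big(\PP(\mathcal A)+TN^{-5/8+\varepsilon}\big)^\beta\quad\text{for }|t|\le T .
\end{equation}
Moreover, if $|t_N|\le N^{5/8-\varepsilon}$, then as $N\to\infty$:
\begin{enumerate}
\item[(i)] $\sqrt N\,\|\mu_{t_N}-\zeta\|_{H^{-4}}$ is bounded in probability;
\item[(ii)] for fixed $k$, the law of $(x_1,\dots,x_k)(t_N)$ tends to $\zeta^{\otimes k}$ in total variation;
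\item[(iii)] for radial $\varphi\in C_c^\infty(\R^2)$, $N\int\varphi\,d(\mu_{t_N}-\mu_0)$ is bounded in probability.
\end{enumerate}
\end{thm}

Collisions are expected to reshape a mean-field system on the Lenard--Balescu time scale $t\sim N$. Physicists have predicted that a vortex with monotone angular velocity escapes this relaxation and evolves only at $t\sim N^2$; see Dubin--O'Neil \cite{DO}, Chavanis--Lemou \cite{ChL} and Fouvry--Chavanis \cite{FC}. This is called \emph{kinetic blocking}. Near the Gaussian, for which $\PP$ is exactly invariant, we can follow \eqref{pv} past the time $N$.

\begin{thm}\label{thm3}
Let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] If $\zeta$ is Gaussian and $\varphi\in C_c^\infty(\R^2)$ is radial, then for all $N\ge2$ and $t\in\R$,
\[
\E\Big|\sqrt N\int\varphi\,d(\mu_t-\mu_0)\Big|\le C\big(N^{-1/2}+|t|N^{-9/8+\varepsilon}\big).
\]
\item[(ii)] Fix $h_1\in C^\infty([0,1])$, and let $\zeta_\delta$ be the profile \eqref{adm} with $h=1+\delta h_1$. There are $\delta_0,C,\beta>0$ such that for $N^{-1/2}\le\delta\le\delta_0$, the estimates \eqref{main1} and \eqref{main2} hold for $\zeta_\delta$ with $\delta T$ in place of $T$ on their right-hand sides.
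\end{enumerate}
\end{thm}

By (i), the random initial fluctuation of the radial profile is still in place at time $N^{9/8-2\varepsilon}$. In (ii), take $\delta=N^{-2/5}$ and $0\ne h_1\in C_c^\infty((0,1))$. Then $\zeta_\delta$ is not a mean-field Gibbs state, and it differs from the Gaussian by much more than the error in \eqref{main1}. Yet it survives until $N^{41/40-2\varepsilon}\gg N$.

\begin{rmk}
One can replace the points by sufficiently small patches of mass $1/N$, using \cite{MP93}. This gives Yudovich solutions of the Euler equations that stay near $\zeta$ in $H^{-4}$ for the same times. They are far from $\zeta$ in $L^1$, so \cite{CL} does not apply to them.
\end{rmk}

\begin{rmk}
We do not reach the predicted lifetime $N^2$, and for a fixed non-Gaussian profile we do not reach $N$. Profiles with jumps or compact support, which \cite{CL} allows, are not covered. Nor do we address the sign condition of \cite{CL}.
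\end{rmk}

Duerinckx--Jabin \cite{DJ} studied a tagged vortex in a background at thermal equilibrium, for smooth kernels. In the sheared case they derived the onset of its relaxation for $t\ll N^{1/20}$; see also Duerinckx--Saint-Raymond \cite{DSR}. Equilibrium fluctuations for the singular kernel are studied by Grotto--Luongo--Romito \cite{GLR}. Near unstable equilibria of Vlasov-type systems the mean-field limit fails at logarithmic times, by Han-Kwan--Nguyen \cite{HKN}.

\subsection{Key ideas}

If $\sum V(x_i)$ were conserved, $\PP$ would be invariant. Its time derivative is in fact of order one. We correct it to a quantity whose derivative is about $N^{-5/8}$, using three properties of a monotone vortex.

The first is that its angular velocity $\Omega$ is monotone, so that $\partial_IV=\chi(\Omega)$ for a smooth $\chi$. The linearized Euler operator has the form $\pth A$, where $A$ is self-adjoint. This is the structure behind Arnold's theorem (cf.\ Gallay--\v Sver\'ak \cite{GS}). The kernel of $\chi(A)-\chi(\Omega)$ cancels the two-body terms and leaves a three-body term of size $N^{-1/2}$ (Lemma \ref{lemb}).

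The second is inviscid damping. The three-body term is resonant and cannot be removed, but averaging it over a time $\eta^{-1}$ reduces it to $N^{-1/2}\eta^{1/2}$. This creates new terms of size $N^{-1}\eta^{-3/2}$, and the two balance at $\eta=N^{-1/4}$. Linear damping for vortices was established by Bedrossian--Coti Zelati--Vicol \cite{BCV}. We need a version that is sharp in the angular mode, and we prove it directly (Lemma \ref{lemdamp}).

The third is the positivity of $\chi(A)$. It makes the corrected measure comparable with $\PP$, with no smallness assumption on $\zeta$ (Lemma \ref{lemw}).

Corrected energies have been used to study the transport of measures in other Hamiltonian systems, notably by Carati--Maiocchi \cite{CM} and Tzvetkov \cite{Tz}. Section 2 builds the two corrections. Section 3 builds the almost invariant measure and proves the theorems.

\section{Normal form method}

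Let $N$ be large, $\ell=\log N$, and $\rho=N^{-A_1}$, where the constant $A_1\ge5$ is fixed in Section 3. We write $f\lesssim g$ for $f\le Cg$, and $f\lap g$ for $f\le C\ell^Cg$. Fix a smooth even cut-off $0\le\vartheta\le1$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. We use $r=|x|$, $\pth=x^\perp\cdot\nabla$ and $G(x)=-\frac1{2\pi}\log|x|$, so that
\begin{equation}\label{xK}
x\cdot K(x-y)=\pth^xG(x-y)=-\pth^yG(x-y).
\end{equation}

Put $w=-\partial_I\zeta$. It is comparable with $\zeta$. The velocity of $\zeta$ is $\Omega x^\perp$, where $\Omega=\frac12\int_0^1\zeta(sI)\,ds$. We have $\partial_I\Omega<0$, and $\Omega-\frac1{4\pi I}$ decays exponentially, with all its derivatives, as $I\to\infty$. This has two consequences.
\begin{itemize}
\item $\Omega$ is a smooth diffeomorphism of the variable $(1+I)^{-1}\in[0,1]$ onto $[0,\Omega(0)]$.
\item The image of $(1+r^2)w\,dx$ under $\Omega$ has density $\lesssim e^{-c/\Omega}$.
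\end{itemize}

Let $\cH=L^2(w\,dx)$. Kernels of operators on $\cH$ are taken with respect to $w\,dx$. Let $\sG$ be the Hilbert--Schmidt operator with kernel $G(x-y)$, and set
\[
A=\Omega-\sG,\qquad \cL=\pth A .
\]
Then $A$ is self-adjoint and commutes with rotations, so $\cL$ is skew-adjoint. On functions of several variables, $\cL$ means the sum of the operators $\cL_j$ acting on each variable.

Throughout this section $\varphi$ is a radial function with $\partial_I\varphi=\chi(\Omega)$, where $\chi\in C^\infty([0,\Omega(0)])$. Both $V$ and all radial functions in $C_c^\infty$ are of this form. We extend $\chi$ to $\R$ as a constant plus a function in $C_c^\infty$. If $\varphi=V$, we keep the extension positive.

\subsection{Statistics and their derivatives}

For a kernel $f$ on $(\R^2)^m$, let $\|f\|_p$ be its norm in $L^p(\zeta^{\otimes m})$, and set
\[
S_m(f)=N^{-m/2}\sum_{i_1,\dots,i_m\text{ distinct}}f(x_{i_1},\dots,x_{i_m}).
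\]
Let $E_j$ be the $\zeta$-average in the $j$-th variable, and let $\Pi=\prod_j(1-E_j)$. The operator $\Pi$ commutes with $\cL$. We call $f$ \emph{canonical} if $\Pi f=f$. Then
\begin{equation}\label{basic}
\E S_m(f)^2\le m!\,\|f\|_2^2\ \text{ for canonical }f,\qquad \E|S_m(f)|\le N^{m/2}\|f\|_1\ \text{ for all }f .
\end{equation}

A kernel is \emph{even} (\emph{odd}) if it is invariant under simultaneous rotations of its arguments, and keeps (changes) its sign under simultaneous reflections. An odd kernel of one variable vanishes. Hence an odd kernel of two variables is canonical.

A dot denotes the derivative along \eqref{pv}. By \eqref{xK},
\begin{equation}\label{q}
\frac d{dt}\sum_i\varphi(x_i)=S_2(q),\qquad q(x,y)=\tfrac12\big[\chi(\Omega(x))-\chi(\Omega(y))\big]\pth^xG(x-y).
\end{equation}
The kernel $q$ is odd. It is also bounded, because $r|\nabla\Omega|$ is bounded and $|\pth^xG(x-y)|\le\min(|x|,|y|)/|x-y|$.

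\begin{lem}\label{lemder}
Let $f$ be a smooth, symmetric, canonical kernel of $m\ge2$ variables with $f,\nabla f\in L^2(\zeta^{\otimes m})$. Put $f^+=\nabla_1f\cdot K(x_1-x_{m+1})$ and $f^d=\nabla_1f\cdot K(x_1-x_2)$. Then
\[
\dot S_m(f)=\Big(1-\frac mN\Big)S_m(\cL f)+\frac m{\sqrt N}S_{m+1}(\Pi f^+)+\frac{m(m-1)}NS_m(f^d).
\]
\end{lem}

\begin{proof}
Differentiation gives $mN^{-1/2}S_{m+1}(f^+)$ plus the last term, according to whether the moving vortex is driven by a new index or by one already present. We have $E_jf^+=0$ for $2\le j\le m$, and $E_{m+1}f^+=\Omega\pth^{x_1}f$. Integrating by parts, with $\nabla\zeta=-wx$ and \eqref{xK}, gives
\[
E_1f^+=-(\pth\sG)_1f(x_{m+1},x_2,\dots,x_m).
\]
Also $E_1E_{m+1}f^+=0$. Therefore $S_{m+1}(f^+-\Pi f^+)=(N-m)N^{-1/2}S_m(\cL_1f)$. By symmetry, $mS_m(\cL_1f)=S_m(\cL f)$.
\end{proof}

\subsection{Quadratic correction}

Let $G_1$ be smooth, radial, and equal to $G$ for $r\ge1$. Set $G_\rho(x)=G_1(x/\rho)-\frac1{2\pi}\log\rho$. Then $G_\rho=G$ for $r\ge\rho$, and $|\nabla^kG_\rho|\lesssim(r+\rho)^{-k}$ for $k\ge1$. Let $\Gamma$ be the operator with kernel $\vartheta(\rho|x|)\vartheta(\rho|y|)G_\rho(x-y)$. Define
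\[
A_\rho=\Omega-\Gamma,\qquad B=\chi(A_\rho)-\chi(\Omega).
\]
Let $b^\flat$ be the kernel of $B$, and let $b=\Pi b^\flat$.

\begin{lem}\label{lemb}
The kernel $b$ is smooth, symmetric and even, and it has the following properties.
\begin{enumerate}
\item[(i)] $b=-a(x,y)G_\rho(x-y)+R(x,y)$. Here $a$ is symmetric, is supported in $\{|x|,|y|\le2/\rho\}$, and satisfies $|\nabla^ka|\lesssim1$ for each $k$. Also $|\nabla^kR|\lap1$ for $k\le2$.
\item[(ii)] $\|\cL b+2q\|_1\lap\rho$.
\item[(iii)] As $N\to\infty$, $b$ converges in $L^2(\zeta^{\otimes2})$ to a limit that does not depend on $A_1$. If $\varphi=V$, there is $\kappa_0\in(0,1]$, depending only on $\zeta$, such that $1+b\ge\kappa_0$ as an operator on $L^2(\zeta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Write $\chi(\lambda)=\mathrm{const}+\int e^{is\lambda}\hat\chi(s)\,ds$, where $\hat\chi$ is a Schwartz function. Let $R_\tau$ be the kernel of $\Gamma e^{i\tau A_\rho}\Gamma$. Applying Duhamel's formula twice gives
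\begin{align*}
b^\flat(x,y)={}&-\frac{\chi(\Omega(x))-\chi(\Omega(y))}{\Omega(x)-\Omega(y)}\,\Gamma(x,y)\\
&-\int\hat\chi(s)\int_0^s\!\!\int_0^\sigma e^{i(s-\sigma)\Omega(x)}R_{\sigma-\sigma'}(x,y)e^{i\sigma'\Omega(y)}\,d\sigma'd\sigma\,ds .
\end{align*}
The first term is $-aG_\rho$. Uniformly in $x$, we have
\[
\|\Gamma\|_\infty+\|\nabla_x\Gamma(x,\cdot)\|_\cH+\|\nabla^2_x\Gamma(x,\cdot)\|_{L^1(w)}\lap1 .
\]
By unitarity, $R_\tau$, $\nabla R_\tau$ and $\nabla_x\nabla_yR_\tau$ are therefore $\lap1$. Next,
\[
\big(e^{i\tau A_\rho}\Gamma(\cdot,y)\big)(z)=e^{i\tau\Omega(z)}\Gamma(z,y)-i\int_0^\tau e^{i(\tau-\sigma)\Omega(z)}R_\sigma(z,y)\,d\sigma
\]
is $\lap1+|\tau|$ pointwise. Hence $|\nabla_x^2R_\tau|\lap1+|\tau|$, and the same holds for $\nabla_y^2R_\tau$. So the second term in $b^\flat$ obeys the bounds claimed for $R$. The same is true of $b-b^\flat$, which consists of $\zeta$-averages of $b^\flat$.

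(ii) The averages of $b^\flat$ are radial, so $\cL b=\cL b^\flat$. By rotation invariance, $\cL b+2q$ is $\pth^x$ applied to the kernel of $[A,B]+[\chi(\Omega),\sG]$. Put $\Delta=\sG-\Gamma$. Since $[A_\rho,\chi(A_\rho)]=0$,
\[
[A,B]+[\chi(\Omega),\sG]=[\chi(\Omega)+B,\Delta].
\]
The kernel $\pth^x\Delta$ is $O(|x|/|x-y|)$, and it vanishes unless $|x-y|<\rho$ or $\max(|x|,|y|)>1/\rho$. Hence $\|\pth^x\Delta\|_1\lesssim\rho$. By rotation invariance we may let $\pth$ fall on $\Delta$ in each product. Since $|b^\flat|\lap1$, (ii) follows.

(iii) Duhamel's formula shows that $\chi$ is Lipschitz for the Hilbert--Schmidt norm on self-adjoint operators. Since $\Gamma\to\sG$ in that norm, $b$ converges. Now let $\varphi=V$, so that $w=\chi(\Omega)\zeta$. For real $f\in L^2(\zeta)$ and $g=f/\chi(\Omega)$,
\[
\int f^2\zeta+\iint b^\flat(x,y)f(x)f(y)\zeta(x)\zeta(y)=\langle g,\chi(A_\rho)g\rangle_\cH\ge\frac{\min\chi}{\max\chi}\int f^2\zeta .
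\]
Restricting to $f$ of mean zero gives the claim for $b$.
\end{proof}

The kernel $b^+$ is too singular for averaging. Its symmetrization is better, thanks to the cancellation behind the conservation of energy.

\begin{lem}\label{lemF}
The symmetrization of $b^+$ equals $F_0+F_1$, where $\|F_1\|_1\lap\rho$. The kernel $F_0$ is symmetric, odd, supported in $\{|x|,|y|,|z|\le2\ell\}$, and satisfies $\|F_0\|_{H^1(\R^6)}\lap1$.
\end{lem}

\begin{proof}
Let $d_1\le d_2\le d_3$ be the side lengths of the triangle $xyz$. Note that $d_3\le2d_2$. We claim that for $d_1\ge\rho$ and $|x|,|y|,|z|\le2\ell$, the symmetrization $b^+_s$ satisfies
\begin{equation}\label{tri}
|b_s^+|\lap1+d_2^{-1},\qquad|\nabla b_s^+|\lap(1+d_1^{-1})(1+d_2^{-1}).
\end{equation}
Write $\nabla_1b=-a\nabla G_\rho+\Phi$, where $\Phi=-(\nabla_1a)G_\rho+\nabla_1R$.

With $a_{xy}=a(x,y)$, the sum of $a_{xy}\nabla G(x-y)\cdot K(x-z)$ over all permutations is
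\[
\frac{\det(x-y,x-z)\,Q}{4\pi^2d_1^2d_2^2d_3^2},\qquad Q=(a_{xy}-a_{xz})\big(|y-z|^2-|x-z|^2\big)+(a_{yz}-a_{xz})\big(|x-z|^2-|x-y|^2\big).
\]
Label the points so that $|x-y|=d_1$. Then $|Q|\lesssim d_1d_2^2$ and $|\nabla Q|\lesssim d_2^2$. The determinant is $O(d_1d_2)$, and its gradient is $O(d_2)$. So this part satisfies \eqref{tri}.

The remaining part is a sum of three terms like $(\Phi(x,y)-\Phi(z,y))\cdot K(x-z)$. Put $d=|x-z|$ and $d'=\min(|x-y|,|z-y|)$. We have $|\Phi|\lap1$ and $|\nabla\Phi(x,y)|\lap1+|x-y|^{-1}$. Hence
\[
|\Phi(x,y)-\Phi(z,y)|\lap\min\{1,\,d(1+1/d')\}.
\]
The term is therefore $\lap1+1/\max(d,d')$, and its gradient is $\lap(1+1/d')/d$. Since $d$ and $d'$ are two different sides, \eqref{tri} follows.

Define $F_0$ by multiplying $b_s^+$ by the three factors $1-\vartheta(d_j/\rho)$ and by $\vartheta(|x|/\ell)\vartheta(|y|/\ell)\vartheta(|z|/\ell)$. The squares of the bounds in \eqref{tri} diverge only logarithmically, so $\|F_0\|_{H^1}\lap1$. The remainder $F_1$ vanishes unless $d_1<2\rho$ or one of the points lies outside the disk of radius $\ell$. The bound $|b^+|\lap(1+|x-y|^{-1})|x-z|^{-1}$ then gives $\|F_1\|_1\lap\rho$.
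\end{proof}

\subsection{Inviscid damping}

The operator $\cL$ vanishes on radial functions. It also vanishes on linear functions, as the proof below shows. Let $P_0$ be the orthogonal projection in $\cH$ onto the sum of these two spaces, and let $P_c=1-P_0$.

\begin{lem}\label{lemdamp}
Let $f=f_n(r)e^{in\theta}\in H^1(\R^2)$ with $n\ne0$, and let $\mathcal J$ be an interval of length $s\ge1/N$. Then
\[
\|1_{\mathcal J}(-i\cL)P_cf\|_\cH^2\lap\frac s{n^2}\,\|\nabla f\|^2_{L^2(dx)} .
\]
\end{lem}

\begin{proof}
For $s\ge1$ this follows from $w\lesssim r^{-2}$, so let $s<1$. On the mode $n$ we have $-i\cL=nA$. The projection is thus $1_{[\lambda-\tau,\lambda+\tau]}(A)$ for some $\lambda\in\R$, with $\tau=s/(2|n|)$. We will use the following bound for functions $\psi$ in the mode $n$:
\begin{equation}\label{agmon}
\|\psi\|_\infty^2\lesssim\|\partial_r\psi\|_{L^2(dx)}\|\psi/r\|_{L^2(dx)}\lesssim|n|^{-1}\|\nabla\psi\|_{L^2(dx)}^2 .
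\end{equation}

\textbf{Step 1.} $|n|=1$.

This mode is explicitly solvable, as Smith--Rosenbluth \cite{SR} observed. Put $\xi=f_n/r$ and $d\nu=wr^3dr$. In this variable the norm is a multiple of that of $L^2(\nu)$, and
\[
A\xi(r)=\int_0^\infty\frac{\xi(r)-\xi(r')}{2\max(r,r')^2}\,d\nu(r'),\qquad \Omega(r)=\int_0^\infty\frac{d\nu(r')}{2\max(r,r')^2}.
\]
Let $\bar\xi(r)$ be the $\nu$-average of $\xi$ on $(0,r)$, and let $J\xi=\xi-\bar\xi$. We have
\[
d\big(\nu((0,r))|\bar\xi|^2\big)=(|\xi|^2-|J\xi|^2)\,d\nu .
\]
So $J$ vanishes on constants and is an isometry on their orthogonal complement. By antisymmetry, the average of $A\xi$ on $(0,r)$ is $\int_r^\infty(\bar\xi(r)-\xi(r'))\,d\nu(r')/(2r'^2)$. Therefore $JA=\Omega J$. Since $|J\xi|\lesssim(1+1/r)\|f\|_\infty$, the quantity to be estimated is at most
\[
C\int_{|\Omega-\lambda|\le\tau}|J\xi|^2d\nu\lesssim\tau\|f\|_\infty^2 .
\]
We conclude by \eqref{agmon}.

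\textbf{Step 2.} Reduction to an energy bound for $|n|\ge2$.

Take $p$ in the mode $n$ and in the range of the projection, with $\|p\|_\cH=1$. Put $\psi=\sG p$ and $e=(A-\lambda)p$. Then $\|e\|_\cH\le\tau$ and
\begin{equation}\label{eig}
(\Omega-\lambda)p=\psi+e .
\end{equation}
Set $\cE=\int|\nabla\psi|^2dx=\langle p,\psi\rangle_\cH$ and $M=\int|\psi|^2r^{-2}dx$. Since $|\langle p,f\rangle_\cH|\le\cE^{1/2}\|\nabla f\|_{L^2(dx)}$, it suffices to prove $\cE\lap\tau/|n|$.

In $\langle p,\psi\rangle_\cH$, use the Cauchy--Schwarz inequality where $|\Omega-\lambda|\le\tau$, and substitute \eqref{eig} elsewhere. Dropping the negative contribution of $|\psi|^2/(\Omega-\lambda)$, we get
\begin{equation}\label{EY}
\cE\le Y+C\sqrt\tau\,\|\psi\|_\infty,\qquad Y:=\int_{\Omega>\lambda+\tau}\frac{|\psi|^2w}{\Omega-\lambda}\,dx\lesssim(\ell+\log|n|)\|\psi\|_\infty^2 .
\end{equation}
If $|n|\ge\ell^2$, then $Y\le\cE/2$ by \eqref{agmon}, and so $\cE\lesssim\tau/|n|$.

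\textbf{Step 3.} $2\le|n|<\ell^2$.

It now suffices to prove $\cE\lap\tau$. Let $r_*\in(0,\infty]$ and $\lambda_*=\Omega(r_*)$, with $\Omega(\infty)=0$. The function $y=r(\Omega-\lambda_*)$ is positive on $(0,r_*)$ and solves
\[
-y''-\frac{y'}r+\frac y{r^2}=\frac{wy}{\Omega-\lambda_*}.
\]
Writing a test function as a multiple of $y$, and then using density, we obtain
\begin{equation}\label{hardy}
\int_{r<r_*}\frac{|g|^2w}{\Omega-\lambda_*}\,dx\le\int_{r<r_*}\Big(|\partial_rg|^2+\frac{|g|^2}{r^2}\Big)dx
\end{equation}
whenever the right side is finite, provided that $g=0$ at $r_*$ if $r_*<\infty$. Let $c_1>0$ be a small constant.

\emph{Case $\lambda\le c_1/\log\ell$.} By \eqref{hardy} with $r_*=\infty$, we have $\int|\psi|^2w/\Omega\le\cE-3M$. Also $\int|\psi|^2w/\Omega\lesssim M$. So this integral is at most $(1-c_0)\cE$ for some constant $c_0>0$. The region $\Omega\ge(1+1/c_0)\lambda$ therefore contributes at most $(1-c_0^2)\cE$ to $Y$. The rest of the region is empty if $\lambda\le0$. Otherwise it contributes at most $C\ell e^{-c/\lambda}\cE$, which is at most $c_0^2\cE/2$ when $c_1$ is small. Now \eqref{EY} gives $\cE\lesssim\tau$.

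\emph{Case $\lambda>c_1/\log\ell$.} We may assume $\lambda+\tau<\Omega(0)$, since otherwise $Y=0$. The annulus $\{\lambda\le\Omega\le\lambda+\tau\}$ has area $\gtrsim\tau$, and $w\ge\ell^{-C}$ on it. By \eqref{eig}, the integral of $|\psi|^2w$ over the annulus is at most $4\tau^2$. So the annulus contains a circle $r=r_*>0$ on which $|\psi|^2\lap\tau$.

Apply \eqref{hardy} to $g=\psi-(r/r_*)\psi(r_*,\theta)$. Since $\lambda\le\lambda_*\le\lambda+\tau$, the triangle inequality gives
\[
Y^{1/2}\le(\cE-3M)^{1/2}+C\ell^C\tau^{1/2}.
\]
Inserting this in \eqref{EY} yields $M\lap\sqrt{\tau\cE}+\tau$. On the other hand, \eqref{EY} and \eqref{agmon} give $\cE\lesssim\ell\sqrt{\cE M}+\sqrt{\tau\cE}$, and so $\cE\lesssim\ell^2M+\tau$. The last two bounds imply $\cE\lap\tau$.
\end{proof}

\subsection{Cubic correction}

\begin{lem}\label{lemc}
There is a smooth, symmetric, even, canonical kernel $c$ of three variables such that
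\[
\|\cL c-\Pi F_0\|_2\lap N^{-1/8},\quad\|c\|_2\lap N^{1/8},\quad\|\nabla c\|_2\lap N^{3/8},\quad\|\nabla^2c\|_2\lap N^{7/8}.
\]
\end{lem}

\begin{proof}
Mollify $F_0$ in each variable with a radial kernel at the scale $N^{-1/8}$. The result $F$ is symmetric and odd, and it is supported where $|x|,|y|,|z|\le3\ell$. Moreover,
\[
\|F-F_0\|_2\lap N^{-1/8},\qquad\|F\|_{H^1(\R^6)}\lap1,\qquad\|F\|_{H^2(\R^6)}\lap N^{1/8}.
\]
Put $\eta=N^{-1/4}$, $f_\pm=(\cL\pm\eta)^{-1}F$, and $c=\frac12\Pi(f_++f_-)$. Reflections anticommute with $\cL$, so they exchange $f_+$ and $f_-$. Hence $c$ is even. Also
\begin{equation}\label{coh}
\cL c=\Pi F-\tfrac\eta2\,\Pi(f_+-f_-).
\end{equation}
Let $f$ be either of $f_\pm$. Unlabelled norms below are those of $\cH^{\otimes3}$, which are equivalent to $\|\cdot\|_2$. We write $\pth$ for the angular derivative in any one variable.

\textbf{Step 1.} $\|f\|+\|\pth f\|\lap\eta^{-1/2}$.

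The odd kernels in the range of $P_0^{\otimes3}$ are sums of terms $g(|z|)\det(x,y)$ and their permutations. None of them is symmetric except zero. So $P_0^{\otimes3}F=0$, and hence $P_0^{\otimes3}f=0$.

Let $F_n$ be the part of $F$ in the mode $n\ne0$ of the first variable. For $s\ge\eta$, divide the spectrum of $-i(\cL_2+\cL_3)$ into intervals of length $s$. The corresponding projections commute with $\nabla_1$. On the range of each, the condition $|\cL|\le s$ confines $-i\cL_1$ to an interval of length $3s$. Lemma \ref{lemdamp} and orthogonality give
\[
\big\|1_{[-s,s]}(-i\cL)P_{c,1}F_n\big\|^2\lap sn^{-2}\|\nabla_1F_n\|^2_{L^2(\R^6)},
\]
where $P_{c,1}$ acts on the first variable. Summing over dyadic $s$, and then over $n$, we obtain
\[
\|P_{c,1}f\|+\|\pth^{x_1}P_{c,1}f\|\lap\eta^{-1/2}.
\]
The same holds in the other two variables. Since $P_0^{\otimes3}f=0$ and $\pth P_0$ is bounded, Step 1 follows.

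\textbf{Step 2.} Derivatives of $f$.

In one variable, $\nabla(\Omega\pth g)=\Omega\pth\nabla g+\Omega O\nabla g+(\nabla\Omega)\pth g$, where $O$ is a constant antisymmetric matrix. The first two terms act on $\nabla g$ as a skew operator in $\cH$. By the $L^2$ bound for $\nabla^2(-\Delta)^{-1}$ and the decay of $w$,
\[
\|\nabla\pth\sG g\|\lesssim\|g\|,\qquad\|\nabla^2\pth\sG g\|\lesssim\|g\|+\|\nabla g\|.
\]
Differentiate $(\cL\pm\eta)f=F$ and treat these nonlocal terms as sources. The energy estimates are
\begin{align}
\eta\|\nabla f\|&\lesssim\|\nabla F\|+\|\pth f\|+\|f\|,\label{d1}\\
\eta\|\nabla^2f\|&\lesssim\|\nabla^2F\|+\|\nabla\pth f\|+\|\nabla f\|+\|\pth f\|+\|f\|.\label{d2}
\end{align}
The same computation, by induction on the order, shows that every derivative of $e^{t\cL}F$ grows at most polynomially in $t$. As $f$ is a Laplace transform of this function, $f$ is smooth and the norms above are finite.

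By \eqref{d1} and Step 1, $\|\nabla f\|\lap\eta^{-3/2}$. Angular derivatives commute with $\cL$, and they cost only a factor $\ell$ on the support of $F$. So any two of them applied to $f$ give a norm $\lap\eta^{-1}N^{1/8}$. Applying \eqref{d1} to $\pth f$ gives $\|\nabla\pth f\|\lap\eta^{-2}N^{1/8}$. Then \eqref{d2} gives $\|\nabla^2f\|\lap\eta^{-3}N^{1/8}$. Together with \eqref{coh}, these bounds prove the lemma.
\end{proof}

We now define
\[
U=\tfrac12S_2(b),\qquad W=N^{-1/2}S_3(c),\qquad\Lambda=\sum_i\varphi(x_i)+U-W .
\]
We say that a random variable \emph{has size} $\alpha$ if it equals $\sum_{m=2}^4S_m(f_m)+Y'$, where the $f_m$ are canonical, $\|f_m\|_2\lap\alpha$, and $\E|Y'|\lap N^2\rho$.

\begin{prop}\label{nf}
The derivatives $\dot\Lambda$, $\dot W$ and $\dot U$ have sizes $N^{-5/8}$, $N^{-1/2}$ and $1$, respectively.
\end{prop}

\begin{proof}
By \eqref{q} and Lemma \ref{lemder},
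\begin{align*}
\dot\Lambda={}&\frac2NS_2(q)+\Big(\frac12-\frac1N\Big)S_2(\cL b+2q)+\frac1NS_2(b^d)+\frac1{\sqrt N}S_3(\Pi b^+-\cL c)\\
&+\frac3{N^{3/2}}S_3(\cL c)-\frac3NS_4(\Pi c^+)-\frac6{N^{3/2}}S_3(c^d).
\end{align*}
The first and fifth terms have size $1/N$. The second goes into $Y'$, by Lemma \ref{lemb}(ii) and \eqref{basic}.

In the third term, the symmetrization of $b^d$ is $\frac12(\nabla_1b(x,y)-\nabla_1b(y,x))\cdot K(x-y)$. It is odd. It is also $\lap1$, by Lemma \ref{lemb}(i) and the identity $\nabla G_\rho\cdot K=0$. So this term has size $1/N$.

The fourth term has size $N^{-5/8}$, by Lemmas \ref{lemF} and \ref{lemc}.

For the sixth term, split $c^+$ at $|x_1-x_4|=\rho$. The outer part has $L^2$ norm $\lap\|\nabla c\|_2$. The inner part has $L^1$ norm $\lesssim\rho\|\nabla c\|_2$ and goes into $Y'$. So this term has size $N^{-1}N^{3/8}$.

In the last term, replace $c^d$ by $k=\frac12(\nabla_1c-\nabla_2c)\cdot K(x_1-x_2)$. The factor $\nabla_1c-\nabla_2c$ changes sign when $x_1$ and $x_2$ are exchanged. Hardy's inequality holds for odd functions of $x_1-x_2\in\R^2$. Apply it to this factor times $\sqrt{\zeta(x_1)\zeta(x_2)}$, and use $\int r^2g^2\zeta\lesssim\int(g^2+|\nabla g|^2)\zeta$. This gives
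\[
\|k\|_2\lesssim\|\nabla c\|_2+\|\nabla^2c\|_2\lap N^{7/8}.
\]
Splitting at $|x_1-x_2|=\rho$ and using the Cauchy--Schwarz inequality,
\[
\|E_1k\|_2\lap\|\nabla c\|_2+\rho\|k\|_2\lap N^{3/8}.
\]
We have $E_3k=0$. Also $E_1E_2k=0$, because it is an odd kernel of one variable. Hence $E_1k$ is canonical, and
\[
S_3(k)=S_3(\Pi k)+2(N-2)N^{-1/2}S_2(E_1k).
\]
The last term thus has size $N^{-3/2+7/8}+N^{-1+3/8}\lesssim N^{-5/8}$.

The same estimates, with $\|\cL c\|_2\lap1$, show that $\dot W$ has size $N^{-1/2}$. Finally, $\dot U=\dot\Lambda+\dot W-S_2(q)$.
\end{proof}

\section{Stability estimate}

Unless stated otherwise, $U$, $W$ and $\Lambda$ are now those of $\varphi=V$. For a constant $A_0\ge1$, set
\[
L=A_0\ell,\qquad\E_*[Y]=\E\big[Ye^{-U}1_{|U|\le2L}\big].
\]

\subsection{Weighted estimates}

We use one external moment inequality. If $f$ is a bounded, symmetric, canonical kernel of two variables and $p>2$, then
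\begin{equation}\label{glz}
\|S_2(f)\|_{L^p(\PP)}\le C\big(p\|f\|_2+p^2N^{-1/2}\|f\|_\infty\big),
\end{equation}
where $C$ is absolute. This follows from Gin\'e--Lata{\l}a--Zinn \cite[Proposition 2.4]{GLZ} and the decoupling theorem of \cite{PM}.

\begin{lem}\label{lemw}
There is $\kappa\in(0,1)$, independent of $A_0$ and $A_1$, such that for large $N$:
\begin{enumerate}
\item[(i)] $\PP(|U|\ge s)\lesssim e^{-\kappa s}$ for $0\le s\le2L$, and $\E_*[1_{\mathcal A}]\lesssim\PP(\mathcal A)^\kappa$ for every event $\mathcal A$;
\item[(ii)] $\E_*|S_m(f)|^{3/2}\lap\|f\|_2^{3/2}$ for every canonical $f$ with $m\le4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\epsilon_0>0$ be small and put $\gamma=1-\kappa_0/2$. By Lemma \ref{lemb}(iii) we can write $b=b_1+b_2$, where $\|b_2\|_2\le\epsilon_0$ and
\[
b_1=\sum_{k\le k_0}\beta_kg_k\otimes g_k,\qquad\beta_k\ge-\gamma .
\]
Here $b_1$ does not depend on $N$, and the $g_k$ are bounded, of mean zero, and orthonormal in $L^2(\zeta)$. With $Z_k=S_1(g_k)$ and $U_2=\frac12S_2(b_2)$,
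\begin{equation}\label{split}
U=\tfrac12\sum_k\beta_kZ_k^2+U_2+O(1).
\end{equation}

Since $|b_2|\lap1$, \eqref{glz} gives $\|U_2\|_{L^p}\le C\epsilon_0p$ for $2<p\le\ell^3$, with $C$ absolute. By Markov's inequality,
\begin{equation}\label{U2}
\PP(|U_2|>s)\lesssim e^{-s/(C'\epsilon_0)}\quad\text{for }s\lesssim\ell^2,
\end{equation}
with $C'$ absolute. Hoeffding's inequality gives $\PP(|Z|>s)\lesssim e^{-cs^2}$. These bounds and \eqref{split} prove the first assertion of (i).

For $|\xi|\le2\ell$, Taylor expansion gives $\E e^{\xi\cdot Z}\lesssim e^{|\xi|^2/2}$. The normalized measure $e^{\xi\cdot Z}\PP$ is a product measure with marginal $(1+g)\zeta$, where $\|g\|_\infty\lesssim\ell N^{-1/2}$. Call its expectation $\E_\xi$. For fixed $\gamma'\in(0,1)$,
\[
e^{\gamma'|Z|^2/2}1_{|Z|\le\ell}\lesssim\int_{|\xi|\le2\ell}e^{\xi\cdot Z-|\xi|^2/(2\gamma')}d\xi .
\]
Therefore, for every $Y\ge0$,
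\begin{equation}\label{hs}
\E\big[Ye^{\gamma'|Z|^2/2}1_{|Z|\le\ell}\big]\lesssim\sup_{|\xi|\le2\ell}\E_\xi Y .
\end{equation}

Let $f$ be canonical, and take its Hoeffding decomposition with respect to $(1+g)\zeta$. Averaging $f$ in one variable against $(1+g)\zeta$ is the same as integrating it against $g\zeta$, so it gains a factor $\ell N^{-1/2}$. Summing over the index of that variable costs $N^{1/2}$. By \eqref{basic}, applied to $(1+g)\zeta$,
\begin{equation}\label{tilt}
\E_\xi S_m(f)^2\lesssim\ell^{2m}\|f\|_2^2 .
\end{equation}

On $\mathcal O=\{|Z|\le\ell,\ |U|\le2L\}$, we have $|U_2|\lesssim\ell^2$ and $e^{-U}\lesssim e^{\gamma|Z|^2/2+|U_2|}$. Fix $\kappa'\in(0,1)$ with $\gamma(1+\kappa')^2<1$. Then choose $\epsilon_0$ so small that, by \eqref{U2}, $\E[e^{4(1+\kappa')|U_2|/\kappa'}1_{\mathcal O}]\lesssim1$. H\"older's inequality and \eqref{hs} with $Y=1$ give
\[
\E\big[e^{-(1+\kappa')U}1_{\mathcal O}\big]+\E\big[e^{\gamma|Z|^2/2+4|U_2|}1_{\mathcal O}\big]\lesssim1 .
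\]
Using H\"older's inequality again, together with \eqref{hs} and \eqref{tilt},
\[
\E\big[|S_m(f)|^{3/2}e^{-U}1_{\mathcal O}\big]\lesssim\E\big[S_m(f)^2e^{\gamma|Z|^2/2}1_{|Z|\le\ell}\big]^{3/4}\lap\|f\|_2^{3/2}.
\]

The event $\{|Z|>\ell,\ |U|\le2L\}$ has probability $\lesssim e^{-c\ell^2}$, and $e^{-U}\le N^{2A_0}$ on it. By H\"older's inequality and \eqref{basic}, we may therefore replace $\mathcal O$ by $\{|U|\le2L\}$ in the last estimate and in the bound for $e^{-(1+\kappa')U}$. This proves (ii). One more application of H\"older's inequality completes (i).
\end{proof}

We now fix $A_0=6/\kappa^2$ and $A_1=2A_0+5$. If $Y$ has size $\alpha$, then Lemma \ref{lemw}(ii) and the bound $e^{-U}\le N^{2A_0}$ give
\begin{equation}\label{size}
\E_*\big[|Y|1_{\mathcal A}\big]\lap\alpha\,\E_*[1_{\mathcal A}]^{1/3}+N^{-3}\quad\text{for every event }\mathcal A .
\end{equation}

\subsection{An almost invariant density}

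Let $\mathcal Y=N\|\mu-\zeta\|_{H^{-4}}^2$, where $\mu$ is the empirical measure of the configuration. We have $\E\mathcal Y\lesssim1$, and moving one point changes $\sqrt{\mathcal Y}$ by $O(N^{-1/2})$. The bounded differences inequality gives
\begin{equation}\label{Ytail}
\PP(\mathcal Y\ge s^2)\lesssim e^{-cs^2}.
\end{equation}
Since $K$ is odd, $|\frac d{dt}\int g\,d\mu_t|\lesssim\|\nabla^2g\|_\infty\lesssim\|g\|_{H^4}$. Hence $|\dot{\mathcal Y}|\lesssim N$. Define
\[
\cD=\zeta^{\otimes N}\,e^{-U+W\vartheta(W)}\,\vartheta(U/L)\,\vartheta(\mathcal Y/\ell^2).
\]

\begin{prop}\label{inv}
$\displaystyle\int_{\R^{2N}}|\dot\cD|\,dX\lap N^{-5/8}$.
\end{prop}

\begin{proof}
We have $\cD=e^{-\Lambda}$ wherever $|W|\le1$, $|U|\le L$ and $\mathcal Y\le\ell^2$. Differentiating each factor gives
\[
\int|\dot\cD|\,dX\lesssim\E_*\Big[|\dot\Lambda|+|\dot W|1_{|W|\ge1}+|\dot U|1_{|U|\ge L}+N1_{\mathcal Y\ge\ell^2}\Big].
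\]
We apply Proposition \ref{nf} and \eqref{size}. The first term is $\lap N^{-5/8}$.

By Lemmas \ref{lemc} and \ref{lemw}(ii), $\E_*[1_{|W|\ge1}]\le\E_*|W|^{3/2}\lap N^{-9/16}$. So the second term is $\lap N^{-1/2-3/16}$.

By Lemma \ref{lemw}(i), $\E_*[1_{|U|\ge L}]\lesssim N^{-6}$. So the third term is $\lap N^{-2}$. By \eqref{Ytail}, the fourth is also $\lesssim N^{-2}$.
\end{proof}

\subsection{Stability in $H^{-4}$}

\begin{lem}\label{lemmain}
Let $T\ge1$, $\lambda\in(0,1)$, and $\sigma=N^{-2}+T\int|\dot\cD|\,dX$. There is an event $\mathcal G$ with
\[
\PP(\mathcal G^c)\lesssim\lambda^\kappa+\sigma/\lambda
\]
such that for all $|t|\le T$:
\begin{enumerate}
\item[(i)] $\mathcal Y(X(t))\le2\ell^2$ on $\mathcal G$;
\item[(ii)] $\E[Y(X(t))1_{\mathcal G}]\lesssim\lambda^{-1}\E_*[Y]$ for every function $Y\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal G$ be the set of configurations $X$ such that
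\[
\cD(X)\ge\lambda\,\zeta^{\otimes N}(X)\quad\text{and}\quad\int_{-T}^T|\dot\cD(X(t))|\,dt\le\frac\lambda2\,\zeta^{\otimes N}(X).
\]
By Lemma \ref{lemw}(i) and \eqref{Ytail}, the first condition fails with probability $\lesssim\lambda^\kappa+N^{-2}$. The flow preserves Lebesgue measure, so by Markov's inequality the second fails with probability at most $4\sigma/\lambda$.

On $\mathcal G$ we have $\cD(X(t))\ge\frac\lambda2\zeta^{\otimes N}(X)>0$ for $|t|\le T$. This gives (i). Changing variables by the flow,
\[
\E[Y(X(t))1_{\mathcal G}]\le\frac2\lambda\int Y\cD\,dX\lesssim\lambda^{-1}\E_*[Y].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{inv}, $\sigma\lesssim TN^{-5/8+\varepsilon}$. After enlarging $C$, we may assume that $N$ is large and $\sigma<1$. Apply Lemma \ref{lemmain}(i) with $\lambda=\sqrt\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
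By Lemmas \ref{lemmain}(ii) and \ref{lemw}(i),
\[
\PP(X(t)\in\mathcal A)\lesssim\lambda^\kappa+\lambda^{-1}\big(\sigma+\PP(\mathcal A)^\kappa\big).
\]
Take $\lambda=(\sigma+\PP(\mathcal A)^\kappa)^{1/2}$ if this is less than one; otherwise there is nothing to prove. This gives \eqref{main2}.

Applying \eqref{main2} with $\varepsilon/2$, we see that events of vanishing $\PP$-probability also have vanishing probability at time $t_N$. Random variables that are bounded in probability under $\PP$ therefore remain so at time $t_N$. Now (i) follows from \eqref{Ytail}.

For (ii), let $\mathcal B\subset\R^{2k}$ be a Borel set and divide the vortices into $\lfloor N/k\rfloor$ disjoint blocks of size $k$. Under $\PP$, the fraction of blocks lying in $\mathcal B$ is within $N^{-1/4}$ of $\zeta^{\otimes k}(\mathcal B)$ with probability tending to one, uniformly in $\mathcal B$. By \eqref{main2}, the same is true at time $t_N$. By exchangeability, the mean of this fraction is the probability that $(x_1,\dots,x_k)(t_N)\in\mathcal B$.

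For (iii), let $U^\varphi$, $W^\varphi$ and $\Lambda^\varphi$ be the quantities of Section 2 for the given $\varphi$. Then
\begin{equation}\label{frozen}
N\int\varphi\,d(\mu_t-\mu_0)=\big[W^\varphi-U^\varphi\big]_0^t+\int_0^t\dot\Lambda^\varphi(X(s))\,ds .
\end{equation}
The variable $W^\varphi-U^\varphi$ is bounded in $L^2(\PP)$. So the boundary terms are bounded in probability. Take $T=\max(1,|t_N|)$ and $\lambda=N^{-\varepsilon/2}$ in Lemma \ref{lemmain}, where we may assume $\varepsilon<1/2$. Then $\PP(\mathcal G)\to1$. By Proposition \ref{nf} and \eqref{size}, the absolute value of the time integral has expectation $\lap\lambda^{-1}TN^{-5/8}\to0$ on $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(i) For Gaussian $\zeta$, the measure $\PP$ is invariant because $\sum|x_i|^2$ is conserved. By Proposition \ref{nf} and \eqref{basic}, $\E|\dot\Lambda^\varphi|\lap N^{-5/8}$. Take expectations of absolute values in \eqref{frozen} and divide by $\sqrt N$.

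(ii) For small $\delta$, the functions $h=1+\delta h_1$ are bounded in every $C^k$ and bounded below. So the estimates of Section 2 are uniform in $\delta$. We may take $\chi=1+\delta\chi_1$, with $\chi_1$ bounded in every $C^k$ and supported in a fixed interval.

The kernels $q$, $b$ and $c$ are linear in $\chi$ and vanish for constant $\chi$. Hence the bounds of Lemma \ref{lemc} and the sizes in Proposition \ref{nf} all gain a factor $\delta$. Also $\|b\|_2\lesssim\delta$. For small $\delta_0$, Lemma \ref{lemw} therefore holds uniformly, with $b_1=0$ in its proof. The proof of Proposition \ref{inv} now gives
\[
\int|\dot\cD|\,dX\lap\delta N^{-5/8}+N^{-2}\lesssim\delta N^{-5/8},
\]
since $\delta\ge N^{-1/2}$. Thus $\sigma\lesssim\delta TN^{-5/8+\varepsilon}$ in Lemma \ref{lemmain}, and \eqref{main1} and \eqref{main2} follow as before.
\end{proof}

\end{document}
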